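\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{natbib}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cov}{\operatorname{cov}_n}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator*{\argmax}{argmax}

\begin{document}

\begin{center}
{\LARGE On the optimality of the LSE over H\"older balls\\[3pt] outside the Donsker regime}
\end{center}
\begin{center}
Claude\\
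Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the least squares estimator (LSE) over the ball of $\alpha$-H\"older functions on $[0,1]^d$, $0<\alpha\le1$, with Gaussian noise. For $\alpha<d/2$ the classical bound on its risk is $n^{-\alpha/d}$, which is polynomially larger than the minimax rate $n^{-2\alpha/(2\alpha+d)}$. That bound is essentially attained on specially built subsets of the ball. We show that on the ball itself the outcome depends on the dimension. For $d=1$ the LSE attains the minimax rate for every $\alpha$, and for $d=2$ it does so up to a logarithmic factor. For $d>4-2\alpha$ and a uniform random design its worst case risk is at least of order $n^{-\alpha(2-\alpha)/d}$, so it is polynomially suboptimal. In particular, the exact rate of the LSE for Lipschitz regression is $n^{-1/d}$ when $d\ge3$. This decides whether the LSE has the minimax exponent in every case except $d=3$, $\alpha\le1/2$. The proofs estimate how the local Gaussian width changes with its center.
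\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We observe $Y_i=f_0(x_i)+\sigma\xi_i$ for $i=1,\dots,n$. The design points $x_i$ lie in $[0,1]^d$, the $\xi_i$ are independent standard Gaussian variables, and $\sigma>0$ is fixed. For $\alpha\in(0,1]$ and $B\in[1,\infty]$ let
\[
\cF=\{f\colon[0,1]^d\to\RR:\ |f(x)-f(y)|\le\|x-y\|^\alpha\text{ for all }x,y\},\qquad
\cF_B=\{f\in\cF:\|f\|_\infty\le B\},
\]
where $\|\cdot\|$ is the Euclidean norm. We assume $f_0\in\cF_B$ and consider the LSE
\begin{equation}\label{eq:lse}
\hat f\in\argmin_{f\in\cF_B}\sum_{i=1}^n\big(Y_i-f(x_i)\big)^2 .
\end{equation}
Its risk is $\EE\|\hat f-f_0\|_n^2$, where $\|g\|_n^2=n^{-1}\sum_ig(x_i)^2$. For equispaced or uniform random designs the minimax risk is of order $n^{-2\alpha/(2\alpha+d)}$ \citep{stone,tsybakov}.

Entropy bounds show that the LSE attains this rate in the Donsker regime $\alpha>d/2$. They give only $n^{-1/2}\log n$ for $\alpha=d/2$, and only $n^{-\alpha/d}$ for $\alpha<d/2$ \citep{bm,vdg}. Rough H\"older classes have served since then as the standard illustration of the limits of least squares. The negative examples of \citet{bm}, however, are subsets of the H\"older ball designed for the purpose. They leave open whether the estimator \eqref{eq:lse} is suboptimal. To our knowledge this has not been decided for any $\alpha<d/2$, even when $d=1$.

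Table~\ref{tab:rates} gives our answer. The LSE is optimal on the line, nearly optimal in the plane, and suboptimal in every dimension $d\ge4$. In dimension three it is suboptimal for $\alpha>1/2$. We do not decide the case $d=3$, $\alpha\le1/2$, although we improve the upper bound there too.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\caption{Worst case risk of the LSE for $\alpha<d/2$. The classical upper bound is $n^{-\alpha/d}$ in every row. Upper bounds hold for all designs. Lower bounds and the last column refer to the uniform random design.}\label{tab:rates}
\vspace{4pt}
\begin{tabular}{l|l|l|l}
\hline
Case & Upper bound & Lower bound & The LSE is\\\hline
$d=1$ & $n^{-2\alpha/(2\alpha+1)}$ & minimax rate & optimal\\
$d=2$ & $(n^{-1}\log^2n)^{\alpha/(1+\alpha)}$ & minimax rate & optimal up to logarithms\\
$d=3$, $\alpha\le1/2$ & $n^{-2\alpha/(3+3\alpha)}$ & minimax rate & undecided\\
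$d>4-2\alpha$ & $n^{-2\alpha/((1+\alpha)d)}$ & $n^{-\alpha(2-\alpha)/d}$ & suboptimal\\
$d\ge3$, $\alpha=1$ & $n^{-1/d}$ (classical) & $n^{-1/d}$ & suboptimal, exact rate\\\hline
\end{tabular}
\end{table}

Our starting point is the idea of \citet{pn} that the optimality of the LSE depends on how much the local Gaussian width \emph{varies} over the constraint set, and not on its size. Outside the Donsker regime the width of a H\"older ball is large, because a H\"older function can follow the noise at the scale of the design spacing. This alone does little harm, since such oscillations are tiny. Bias arises when the LSE can follow the noise better by flattening the signal. We bound this incentive from both sides.

\subsection{Related Literature}

\citet{chatterjee} expressed the risk of a convex constrained LSE through the local Gaussian width at the true parameter. \citet[Corollary 2.19]{pn} showed that minimax optimality amounts to a Lipschitz property of this width as a function of its center. We borrow three devices from their proofs: the concavity of the width in its center, its maximality at the center of a symmetric set, and the comparison of widths at two centers. Their examples include ellipsoids, $\ell_p$ balls and isotonic regression, but not H\"older balls. Further general results on widths and the risk of projections appear in \citet{pz} and \citet{shang}.

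For other non-Donsker classes both outcomes are known. The LSE is optimal up to logarithms in multivariate isotonic regression \citep{hwcs} and in several problems indexed by sets \citep{han}. It is suboptimal for support functions \citep{krg} and for convex regression in dimension at least five \citep{kggs}. Those lower bounds also compare the fit to the noise near two different functions, and they are the closest precedents for ours. Their hard functions have a neighborhood of markedly smaller complexity. When $\alpha<1$, Proposition~\ref{prop:width} below shows that the local widths of a H\"older ball agree to leading order at the relevant radius, so we must detect a lower order difference. \citet{kpr} proved that for fixed designs any suboptimality of the LSE comes from its bias.

Our lower bound uses the duality between H\"older functions and optimal transport with cost $\|x-y\|^\alpha$; see \citet{bb} for the associated matching problem. We perturb the sample in two opposite directions so that first order terms cancel. This device is familiar from arguments of Mermin--Wagner type \citep{pfister}.

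\subsection{Notation and Definitions}

Throughout $n\ge2$. The letter $C$ and the symbols $\lesssim,\gtrsim,\asymp$ involve constants that depend only on $\alpha,d,\sigma$. We put $\rho=n^{-1/d}$ and $\bar\xi=n^{-1}\sum_i\xi_i$. We write $\cov(u,v)=n^{-1}\sum_i(u_i-\bar u)v_i$, identifying a function with its values on the design. Define
\[
Z(f)=\frac1n\sum_{i=1}^n\xi_if(x_i),\qquad G(f)=\cov(\xi,f).
\]
Adding a constant to $f$ does not change $G(f)$, and
\begin{equation}\label{eq:ZG}
|Z(f)-G(f)|\le|\bar\xi|\,\|f\|_n,\qquad \EE\bar\xi^2=1/n .
\end{equation}

\begin{definition}[Local widths]
For a fixed design, $f_0\in\cF_B$ and $t,b\ge0$, let
\begin{align*}
w_{f_0}(t)&=\EE\sup\{Z(f-f_0):f\in\cF_B,\ \|f-f_0\|_n\le t\},\\
V(b)&=\EE\sup\{G(f):f\in\cF,\ \|f\|_\infty\le b\},\qquad W=\EE\sup_{f\in\cF}G(f).
\end{align*}
\end{definition}

We use the entropy bound of \citet{kt} in the following form. For each $b\in(0,1]$ there is a set $\cN_b\subset\cF$ with
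\begin{equation}\label{eq:kt}
\log|\cN_b|\lesssim b^{-d/\alpha},
\end{equation}
such that every $f\in\cF$ satisfies $\|f-c-u\|_\infty\le b$ for some $u\in\cN_b$ and $c\in\RR$.

\subsection{Organization}

Section~\ref{sec:main} begins with two estimates for widths and then proves the upper and lower bounds on the risk. Section~\ref{sec:examples} works out what they say in each dimension, and Section~\ref{sec:discussion} lists what remains open. The appendices contain the proofs of the technical lemmas.

\section{Main Results}\label{sec:main}

The vectors $(f(x_i))_{i\le n}$ with $f\in\cF_B$ form a closed convex set. For a fixed design we are therefore in a Gaussian sequence model with a convex constraint. After rescaling by $\sqrt n$, the following is a consequence of \citet[Theorem 1.1]{chatterjee}, stated in \citet[Lemma 2.1]{pn}.

\begin{lemma}\label{lem:chatterjee}
Let $t_*=\argmax_{t\ge0}[\sigma w_{f_0}(t)-t^2/2]$. Then $\EE\|\hat f-f_0\|_n^2\lesssim t_*^2+\sigma^2/n$.
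\end{lemma}

The next lemma bounds any width by a width at the origin. It matters that the coefficient of $V(b)$ is exactly one, because $V(b)$ can be far larger than the risk and will have to cancel.

\begin{lemma}\label{lem:center}
Let $\cA\subset\cF$ be nonempty, and suppose $\|f-f_0\|_n\le t$ for all $f\in\cA$. For every design and every $b\in(0,1]$,
\[
\EE\sup_{f\in\cA}G(f)\le V(b)+Ct\sqrt{b^{-d/\alpha}/n}.
\]
\end{lemma}

\begin{proof}
For $u\in\cF$ let $S_u=\{f\in\cF:\|f-u\|_\infty\le b\}$. Convexity of $\cF$ gives $\frac12S_u+\frac12S_{-u}\subset S_0$. Since $S_{-u}=-S_u$ and the noise is symmetric, it follows that $\EE\sup_{S_u}G\le V(b)$.

For $u\in\cN_b$ let $\cA_u$ consist of those $f\in\cA$ for which $f-c\in S_u$ for some constant $c$. These sets cover $\cA$. Discard the empty ones and put $M_u=\sup_{f\in\cA_u}G(f-f_0)$. Since $\EE G(f_0)=0$, we have $\EE M_u\le V(b)$. As a function of $\xi$, each $M_u$ is Lipschitz with constant $t/\sqrt n$. Gaussian concentration and the sub-Gaussian maximal inequality give
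\[
\EE\max_uM_u\le V(b)+t\sqrt{2\log|\cN_b|/n}.
\]
Now apply \eqref{eq:kt}.
\end{proof}

\begin{corollary}\label{cor:increments}
For every design and every $\ell\in(0,1]$,
\begin{equation}\label{eq:increment}
V(2\ell^\alpha)-V(\ell^\alpha)\lesssim\ell^\alpha\min\{1,(n\ell^d)^{-1/2}\}.
\end{equation}
If $d>2\alpha$, then also $W-V(\ell^\alpha)\lesssim\ell^\alpha(n\ell^d)^{-1/2}$.
\end{corollary}

\begin{proof}
We have $0\le V(b)\le b$, which gives the first term of the minimum. The second is Lemma~\ref{lem:center} with $f_0=0$, $b=\ell^\alpha$ and $t=2b$.

Every $f\in\cF$ is bounded by $d^{\alpha/2}$ after subtracting a constant, so the lemma also gives $W-V(1)\lesssim n^{-1/2}$. Add to this the increments $V(2b)-V(b)\lesssim b^{1-d/(2\alpha)}n^{-1/2}$ over $b=2^j\ell^\alpha\le1$, $j\ge0$. They decrease geometrically when $d>2\alpha$.
\end{proof}

\subsection{Upper bounds on the worst case risk of the LSE}\label{sec:upper}

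We want to show that the width around an arbitrary $f_0$ is almost as large as the width around zero. To do so we must add fine oscillations to $f_0$ without raising its H\"older constant at all. Shrinking all oscillations by a common factor would lose too much. The next lemma shrinks those of length $\ell$ only by a fraction of order $(\ell/R)^{1-\alpha}$, where $R$ is a smoothing scale.

For $R\in(0,1]$ and $j\ge0$ define
\begin{equation}\label{eq:weights}
\ell_j=2^{-j/\alpha}R,\qquad q_j=\Big(\frac{\ell_j}{\ell_j+R}\Big)^{1-\alpha},\qquad p_j=q_{j-1}-q_j\ge0,
\end{equation}
with $q_{-1}=1$.

\begin{lemma}\label{lem:room}
For each $f\in\cF$ there is a function $u$ with the following property. Whenever $h_j\in\cF$ and $0\le h_j\le\ell_j^\alpha$ for all $j\ge0$, the function $g=u+\sum_{j\ge0}p_jh_j$ belongs to $\cF$ and satisfies $\|g-f\|_\infty\le R^\alpha$.
\end{lemma}

The proof is in Appendix~\ref{app:upper}. We apply the lemma with each $h_j$ chosen to fit the noise as well as possible. The resulting loss of width is measured by
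\begin{equation}\label{eq:Delta}
\Delta(R)=R^{\alpha-1}\sum_{j\ge0}\ell_j\min\{1,(n\ell_j^d)^{-1/2}\}
\lesssim R^{\alpha-1}\times
\begin{cases}
\sqrt{R/n},&d=1,\\
n^{-1/2}\log n,&d=2,\\
n^{-1/d},&d\ge3.
\end{cases}
\end{equation}
For $d=1$ this sum is bounded by the geometric series $\sum_j\sqrt{\ell_j/n}$. For $d\ge2$ the terms with $\ell_j<\rho$ add up to $O(\rho)$. Among the remaining terms, there are $O(\log n)$ equal to $\rho$ when $d=2$, and they decrease geometrically as $\ell_j$ grows when $d\ge3$.

\begin{proposition}\label{prop:width}
For every design, $f_0\in\cF_B$, $R\in(0,1]$ and $t\ge0$,
\begin{align}
w_{f_0}(t)&\le V(R^\alpha/2)+Ct(nR^d)^{-1/2},\label{eq:wupper}\\
w_{f_0}(2R^\alpha)&\ge V(R^\alpha/2)-C\Delta(R).\label{eq:wlower}
\end{align}
\end{proposition}

\begin{proof}
The first bound follows from \eqref{eq:ZG} and Lemma~\ref{lem:center} with $b=R^\alpha/2$.

For the second, let $f$ be $f_0$ truncated to the interval $[-(B-R^\alpha),B-R^\alpha]$. Then $f\in\cF$ and $\|f-f_0\|_\infty\le R^\alpha$. Every $g$ produced from $f$ by Lemma~\ref{lem:room} lies in $\cF_B$ and is within $2R^\alpha$ of $f_0$.

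Since $G$ ignores constants, the expected supremum of $G(h_j)$ over admissible $h_j$ equals $v_j:=V(\ell_j^\alpha/2)$. The function $u$ does not depend on $\xi$, so $\EE G(u-f_0)=0$. Maximizing over each $h_j$ separately and using \eqref{eq:ZG}, we get
\[
w_{f_0}(2R^\alpha)\ge\sum_{j\ge0}p_jv_j-\frac{2R^\alpha}{\sqrt n}
=v_0-\sum_{j\ge0}q_j(v_j-v_{j+1})-\frac{2R^\alpha}{\sqrt n}.
\]
The equality is summation by parts, using $v_j\to0$.

We have $q_j\le(\ell_j/R)^{1-\alpha}$. Since $\ell_{j+1}^\alpha=\ell_j^\alpha/2$, inequality \eqref{eq:increment} gives $v_j-v_{j+1}\lesssim\ell_j^\alpha\min\{1,(n\ell_j^d)^{-1/2}\}$. Hence the last sum is at most $C\Delta(R)$. Finally, $R^\alpha/\sqrt n$ is at most the term $j=0$ of $\Delta(R)$.
\end{proof}

\begin{theorem}\label{thm:upper}
For every $\alpha\in(0,1]$, $B\in[1,\infty]$ and every design $x_1,\dots,x_n\in[0,1]^d$,
\[
\sup_{f_0\in\cF_B}\EE\|\hat f-f_0\|_n^2\lesssim
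\begin{cases}
n^{-2\alpha/(2\alpha+1)},&d=1,\\
(n^{-1}\log^2n)^{\alpha/(1+\alpha)},&d=2,\\
n^{-2\alpha/((1+\alpha)d)},&d\ge3.
\end{cases}
\]
\end{theorem}

\begin{proof}
Fix $R\in(0,1]$ and compare the criterion of Lemma~\ref{lem:chatterjee} at $t_*$ and at $2R^\alpha$. The terms $V(R^\alpha/2)$ in Proposition~\ref{prop:width} cancel, leaving
\[
\frac{t_*^2}{2}\le2R^{2\alpha}+\sigma\big[w_{f_0}(t_*)-w_{f_0}(2R^\alpha)\big]
\le2R^{2\alpha}+Ct_*(nR^d)^{-1/2}+C\Delta(R).
\]
Therefore
\[
\EE\|\hat f-f_0\|_n^2\lesssim R^{2\alpha}+\frac1{nR^d}+\Delta(R).
\]
Take $R=n^{-1/(2\alpha+1)}$ if $d=1$, $R=(n^{-1/2}\log n)^{1/(1+\alpha)}$ if $d=2$, and $R=\rho^{1/(1+\alpha)}$ if $d\ge3$. In each case $R\le1$, and by \eqref{eq:Delta} all three terms are $O(R^{2\alpha})$.
\end{proof}

\subsection{Lower bounds on the worst case risk of the LSE}\label{sec:lower}

In this subsection $d\ge3$. The design points $X_1,\dots,X_n$ are independent, uniform on $[0,1]^d$, and independent of the noise. Expectations are over both design and noise, and $V$ and $W$ are functions of the design.

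We will show that a H\"older function which correlates with a slow wave cannot fit the noise as well as the best H\"older function does. For $x\in([0,1]^d)^n$ and $m\in\RR^n$ put
\[
T(x,m)=\sup_{f\in\cF}\frac1n\sum_{i=1}^n(m_i-\bar m)f(x_i),
\]
so that $\EE T(X,\xi)=\EE W$. Moving the points in two nearly opposite ways raises $T$, on average, only to second order.

\begin{lemma}\label{lem:second}
Let $x_1,\dots,x_n$ be distinct points of the cube, and let $\delta_i=\min_{j\ne i}\|x_i-x_j\|$. Suppose that the points $x_i+e_i^+$ and $x_i+e_i^-$ also lie in the cube. Then
\begin{multline*}
\frac{T(x+e^+,m)+T(x+e^-,m)}2-T(x,m)\\
\le\frac1n\sum_{i=1}^n|m_i-\bar m|\Big[\delta_i^{\alpha-2}\big(\|e_i^+\|^2+\|e_i^-\|^2\big)+\delta_i^{\alpha-1}\|e_i^++e_i^-\|\Big].
\end{multline*}
\end{lemma}

Next, adding a wave to the noise can be compensated by a small motion of the design. Let $\kappa$ be a positive multiple of $2\pi$, and let $\psi(x)=\cos(\kappa x^{(1)})$, where $x^{(1)}$ is the first coordinate of $x$.

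\begin{lemma}\label{lem:flow}
There is a flow $(x,z)\mapsto(x^\tau,z^\tau)$, $\tau\in\RR$, on $[0,1]^d\times\RR$ that preserves the product of the uniform and the standard Gaussian distributions. Replacing $z$ by $-z$ replaces $x^\tau$ by $x^{-\tau}$. For $|\tau|\le1$,
\begin{gather*}
|z^\tau-z-\tau\psi(x)|\le\tau^2(1+|z|),\\
\|x^\tau-x\|\le\frac{|\tau|(1+|z|)}\kappa,\qquad
\|x^\tau+x^{-\tau}-2x\|\le\frac{2\tau^2(1+|z|)^2}\kappa .
\end{gather*}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:lower}. Together they give the following tradeoff.

\begin{proposition}\label{prop:response}
Let $\kappa\le1/\rho$ and $0\le\tau\le1$. Let $f$ be a random element of $\cF$, which may depend on $(X,\xi)$, with $\EE\|f\|_n^2<\infty$. Then
\[
\EE G(f)+\tau\,\EE\cov(\psi,f)\le\EE W+C\tau^2\Big[\kappa^{-2}\rho^{\alpha-2}+\big(\EE\|f\|_n^2\big)^{1/2}\Big].
\]
\end{proposition}

\begin{proof}
Apply the flow to each pair $(X_i,\xi_i)$, and call the result $(X_i^\tau,\xi_i^\tau)$. By the first estimate of Lemma~\ref{lem:flow} and the Cauchy--Schwarz inequality,
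\begin{equation}\label{eq:shift}
G(f)+\tau\cov(\psi,f)\le T(X,\xi^\tau)+\tau^2\Big(\frac1n\sum_i(1+|\xi_i|)^2\Big)^{1/2}\|f\|_n .
\end{equation}
The expectation of the last term is at most $2\tau^2(\EE\|f\|_n^2)^{1/2}$.

The pair $(X^\tau,\xi^\tau)$ has the same law as $(X,\xi)$, and $X$ is recovered from it by running the flow for time $-\tau$. Thus $\EE T(X,\xi^\tau)=\EE T(X^{-\tau},\xi)$. Replacing $\xi$ by $-\xi$ and using $T(x,-m)=T(x,m)$ shows that this also equals $\EE T(X^\tau,\xi)$. Hence
\[
\EE T(X,\xi^\tau)=\tfrac12\,\EE\big[T(X^\tau,\xi)+T(X^{-\tau},\xi)\big].
\]
Apply Lemma~\ref{lem:second} with $e_i^\pm=X_i^{\pm\tau}-X_i$ and the remaining estimates of Lemma~\ref{lem:flow}. The $\delta_i$ are independent of $\xi$, so
\[
\EE T(X,\xi^\tau)-\EE W\lesssim\tau^2\big[\kappa^{-2}\EE\delta_1^{\alpha-2}+\kappa^{-1}\EE\delta_1^{\alpha-1}\big].
\]
A union bound gives $\PP(\delta_1\le s)\lesssim(s/\rho)^d$. Therefore $\EE\delta_1^{-q}\lesssim\rho^{-q}$ for $q=2-\alpha$ and $q=1-\alpha$, both of which lie in $[0,d)$. Since $\kappa\rho\le1$, the right side above is at most $C\tau^2\kappa^{-2}\rho^{\alpha-2}$. Taking expectations in \eqref{eq:shift} completes the proof.
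\end{proof}

\begin{theorem}\label{thm:lower}
Let $\alpha\in(0,1]$, $d>4-2\alpha$ and $B\in[1,\infty]$. For all $n$ larger than a constant depending on $\alpha,d,\sigma$, there is a deterministic $f_0\in\cF_B$ such that, under the uniform random design,
\[
\EE\|\hat f-f_0\|_n^2\gtrsim n^{-\alpha(2-\alpha)/d}.
\]
\end{theorem}

\begin{proof}
The hypothesis forces $d\ge3$. Let $\kappa\le1/\rho$ be a positive multiple of $2\pi$, to be chosen below, and put $f_0=\frac12\kappa^{-\alpha}\psi$. Since
\[
|\psi(x)-\psi(y)|\le\min\{2,\kappa\|x-y\|\}\le2(\kappa\|x-y\|)^\alpha,
\]
we have $f_0\in\cF_B$. Suppose that
\begin{equation}\label{eq:contra}
\big(\EE\|\hat f-f_0\|_n^2\big)^{1/2}\le\kappa^{-\alpha}/16 .
\end{equation}

\textsc{Step 1: the LSE fits the noise almost optimally.} Let $h\in\cF$ satisfy $\|h\|_\infty\le\kappa^{-\alpha}$. Then $h\in\cF_B$, so \eqref{eq:lse} gives
\[
\sigma Z(\hat f-h)\ge\tfrac12\|\hat f-f_0\|_n^2-\tfrac12\|h-f_0\|_n^2\ge-2\kappa^{-2\alpha}.
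\]
By \eqref{eq:ZG},
\[
G(\hat f)\ge G(h)-2\kappa^{-2\alpha}/\sigma-|\bar\xi|\big(\|\hat f-f_0\|_n+2\kappa^{-\alpha}\big).
\]
Take the supremum over $h$ and then expectations. Using \eqref{eq:contra} and Corollary~\ref{cor:increments} with $\ell=1/\kappa$, we obtain
\begin{equation}\label{eq:step1}
\EE G(\hat f)\ge\EE W-C\big[\kappa^{-2\alpha}+\kappa^{-\alpha}(\kappa\rho)^{d/2}\big].
\end{equation}

\textsc{Step 2: the LSE correlates with the wave.} We have $\EE\cov(\psi,\psi)=\frac12(1-1/n)\ge\frac14$ and $|\cov(\psi,\hat f-f_0)|\le\|\hat f-f_0\|_n$. Hence \eqref{eq:contra} gives
\begin{equation}\label{eq:step2}
\EE\cov(\psi,\hat f)\ge\kappa^{-\alpha}/8-\kappa^{-\alpha}/16=\kappa^{-\alpha}/16.
\end{equation}

\textsc{Step 3: the two properties are incompatible.} By \eqref{eq:contra} and $\kappa\rho\le1$,
\[
(\EE\|\hat f\|_n^2)^{1/2}\le\kappa^{-\alpha}\le\kappa^{-2}\rho^{\alpha-2}.
\]
Apply Proposition~\ref{prop:response} to $\hat f$ with $\tau=A\kappa^{-\alpha}$, where $0<A\le\kappa^\alpha$. Insert \eqref{eq:step1} and \eqref{eq:step2}, and divide by $\kappa^{-2\alpha}$. This gives
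\begin{equation}\label{eq:final}
\frac A{16}\le C_1\Big[1+\kappa^{\alpha+d/2}\rho^{d/2}+A^2\kappa^{-2}\rho^{\alpha-2}\Big],
\end{equation}
where $C_1\ge1$ depends only on $\alpha,d,\sigma$.

Set $A=64C_1$, and let $\kappa$ be the smallest multiple of $2\pi$ that is at least $A\rho^{\alpha/2-1}$. For large $n$ both requirements $\kappa\le1/\rho$ and $A\le\kappa^\alpha$ hold. The third term in the bracket is at most $1$. The second is of order $\rho^{\alpha(d+2\alpha-4)/4}$, which tends to zero because $d>4-2\alpha$. For large $n$, then, \eqref{eq:final} implies $4C_1\le3C_1$, which is false.

So \eqref{eq:contra} fails, and the risk exceeds $\kappa^{-2\alpha}/256\asymp\rho^{\alpha(2-\alpha)}$.
\end{proof}

\section{Examples}\label{sec:examples}

For a random design one often measures the loss in $L_2([0,1]^d)$. The next lemma, proved in Appendix~\ref{app:examples}, shows that this changes none of the rates.

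\begin{lemma}\label{lem:l2}
Under the uniform random design, Theorems~\ref{thm:upper} and~\ref{thm:lower} remain true with $\|\cdot\|_n$ replaced by the $L_2([0,1]^d)$ norm. This holds for any measurable choice of minimizer in \eqref{eq:lse}.
\end{lemma}

\subsection{Examples with optimal LSE}

\subsubsection{Rough functions of one variable}

Let $d=1$, with an equispaced or uniform design. Theorem~\ref{thm:upper} matches the minimax lower bound, so
\[
\sup_{f_0\in\cF_B}\EE\|\hat f-f_0\|_n^2\asymp n^{-2\alpha/(2\alpha+1)}\qquad\text{for every }\alpha\in(0,1].
\]
For $\alpha<1/2$ this improves the classical rate $n^{-\alpha}$ by a power of $n$. For $\alpha=1/2$ it removes the logarithm. The suboptimality found by \citet{bm} for subsets of the ball thus disappears when one minimizes over the whole ball.

The usual fixed point argument cannot give this result. Take $x_i=i/n$. Every vector with entries $\pm n^{-\alpha}/2$ obeys the H\"older condition on the design, and so extends to a member of $\cF_B$ \citep{mcshane}. Choosing the signs to match those of the noise gives
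\[
w_0(t)\ge n^{-\alpha}/\sqrt{2\pi}\qquad\text{for }t\ge n^{-\alpha}/2.
\]
In this range, $\sigma w_0(t)\le t^2$ therefore forces $t^2\gtrsim n^{-\alpha}$. For $\alpha<1/2$ the width is much larger than the risk, and only its variation between centers is small.

\subsubsection{Functions of two variables}

For $d=2$ the minimax rate is $n^{-\alpha/(1+\alpha)}$. Theorem~\ref{thm:upper} places the LSE within a factor $(\log n)^{2\alpha/(1+\alpha)}$ of it. Every $\alpha<1$ lies outside the Donsker regime here, and the classical bound is $n^{-\alpha/2}$. For $\alpha=1$ our bound is the classical one.

\subsection{Examples with suboptimal LSE}

\subsubsection{Lipschitz regression}

Let $\alpha=1$ and $d\ge3$, with a uniform random design. Theorems~\ref{thm:upper} and~\ref{thm:lower} match, and give
\[
\sup_{f_0\in\cF_B}\EE\|\hat f-f_0\|_n^2\asymp n^{-1/d}.
\]
The minimax rate is $n^{-2/(d+2)}$. The hard function is a single cosine whose amplitude and wavelength are both of order $n^{-1/(2d)}$.

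\subsubsection{H\"older regression in higher dimensions}

The exponent in Theorem~\ref{thm:lower} is smaller than the minimax exponent by
\[
\frac{2\alpha}{2\alpha+d}-\frac{\alpha(2-\alpha)}d=\frac{\alpha^2(d+2\alpha-4)}{d(2\alpha+d)}>0.
\]
Hence the LSE is polynomially suboptimal for all $\alpha\in(0,1]$ when $d\ge4$, and for $\alpha>1/2$ when $d=3$. The lower bound is an average over designs, so for each large $n$ it also holds for some fixed design.

The classical upper bound is nevertheless not sharp for any $\alpha<1$ in these dimensions. Theorem~\ref{thm:upper} multiplies its exponent $\alpha/d$ by $2/(1+\alpha)>1$.

\section{Discussion}\label{sec:discussion}

Failure of the Donsker condition does not determine whether least squares is optimal on a H\"older ball. The LSE keeps the minimax exponent in dimensions one and two however rough the class is, and it loses that exponent from dimension four onward. Both conclusions come from comparing local Gaussian widths at different centers.

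Several questions remain. We have not decided the case $d=3$, $\alpha\le1/2$, and we do not know whether the logarithm for $d=2$ is needed. For $d\ge3$ and $\alpha<1$ our upper and lower exponents differ. In these dimensions, smoothing at scale $R$ leaves a signal with slope of order $R^{\alpha-1}$. Our upper bound on the width lost to this slope is linear in the slope, while our lower bound is quadratic. If the loss is quadratic for random designs, the threshold for suboptimality should be exactly $d=4-2\alpha$. We have no proof of this.

The lower bound also relies on moving the design points, so it does not cover the regular grid. Finally, smoothness $\alpha>1$ would need a replacement for the infimal convolution used in Lemma~\ref{lem:room}.

\appendix

\section{Proofs for Section~\ref{sec:main}}

\subsection{Proofs for Section~\ref{sec:upper}}\label{app:upper}

\begin{proof}[Proof of Lemma~\ref{lem:room}]
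If $\alpha=1$, then all $p_j$ vanish and we take $u=f$. Let $\alpha<1$. Following the construction of \citet{mcshane}, define
\[
\omega(s)=(s+R)^\alpha-R^\alpha,\qquad u(x)=\inf_{y\in[0,1]^d}\big\{f(y)+\omega(\|x-y\|)\big\}.
\]
The function $\omega$ is increasing and concave with $\omega(0)=0$, so it is subadditive. Consequently
\begin{equation}\label{eq:umod}
|u(x)-u(y)|\le\omega(\|x-y\|).
\end{equation}
Taking $y=x$ in the infimum gives $u\le f$. Since $\omega(s)\ge s^\alpha-R^\alpha$ and $f\in\cF$, we also have $u\ge f-R^\alpha$. The function $h=\sum_jp_jh_j$ satisfies $0\le h\le R^\alpha$, so $\|u+h-f\|_\infty\le R^\alpha$.

It remains to check the H\"older condition. Let $\Lambda$ be a positive random variable with
\[
\PP(\Lambda\le s)=\Big(\frac s{s+R}\Big)^{1-\alpha},\qquad s\ge0 .
\]
By \eqref{eq:weights}, $p_0=\PP(\Lambda>\ell_0)$ and $p_j=\PP(\ell_j<\Lambda\le\ell_{j-1})$ for $j\ge1$. Thus, for $s=\|x-y\|$,
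\begin{align*}
|h(x)-h(y)|&\le\sum_{j\ge0}p_j\min\{s^\alpha,\ell_j^\alpha\}\le\EE\min\{s^\alpha,\Lambda^\alpha\}\\
&=\int_0^s\alpha t^{\alpha-1}\PP(\Lambda>t)\,dt
=\int_0^s\alpha\big[t^{\alpha-1}-(t+R)^{\alpha-1}\big]dt=s^\alpha-\omega(s).
\end{align*}
Adding this to \eqref{eq:umod} shows that $u+h\in\cF$.
\end{proof}

\subsection{Proofs for Section~\ref{sec:lower}}\label{app:lower}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
We may assume $\bar m=0$. Let $I=\{i:m_i>0\}$ and $J=\{j:m_j<0\}$. Call $(\pi_{ij})_{i\in I,j\in J}$ a plan if its entries are nonnegative, its row sums are $|m_i|$, and its column sums are $|m_j|$. For any plan and any positions $y_1,\dots,y_n$ in the cube, we have $\sum_im_if(y_i)=\sum_{i,j}\pi_{ij}(f(y_i)-f(y_j))$. Therefore
\begin{equation}\label{eq:weak}
T(y,m)\le\frac1n\sum_{i,j}\pi_{ij}\|y_i-y_j\|^\alpha .
\end{equation}
Since $\|x-y\|^\alpha$ is a metric, the Kantorovich--Rubinstein theorem \citep[Theorem 1.14]{villani} provides a plan for which \eqref{eq:weak} is an equality at $y=x$. Fix such a plan.

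Concavity of $t\mapsto t^{\alpha/2}$ gives, for $v\ne0$ and every $p\in\RR^d$,
\[
\|v+p\|^\alpha\le\|v\|^\alpha+\frac\alpha2\|v\|^{\alpha-2}\big(2\langle v,p\rangle+\|p\|^2\big).
\]
Apply this with $v=x_i-x_j$ and $p=p^\pm:=e_i^\pm-e_j^\pm$, and average over the two signs. Writing $a_i=\|e_i^+\|^2+\|e_i^-\|^2$ and $b_i=\|e_i^++e_i^-\|$, we get
\begin{align*}
\frac{\|v+p^+\|^\alpha+\|v+p^-\|^\alpha}2-\|v\|^\alpha
&\le\|v\|^{\alpha-2}(a_i+a_j)+\|v\|^{\alpha-1}(b_i+b_j)\\
&\le\big(\delta_i^{\alpha-2}a_i+\delta_i^{\alpha-1}b_i\big)+\big(\delta_j^{\alpha-2}a_j+\delta_j^{\alpha-1}b_j\big).
\end{align*}
The second step uses $\|v\|\ge\max\{\delta_i,\delta_j\}$ and $\alpha\le1$. Multiply by $\pi_{ij}/n$, sum over $i$ and $j$, and use \eqref{eq:weak} at $y=x+e^+$ and $y=x+e^-$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
The flow leaves the last $d-1$ coordinates of $x$ unchanged. Write $y$ for the first coordinate, put $a(y)=\sin(\kappa y)/\kappa$, and solve
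\[
\dot y=z\,a(y),\qquad\dot z=a'(y)=\cos(\kappa y).
\]
Since $|\dot z|\le1$, solutions exist for all times. Since $a(0)=a(1)=0$, the strip $[0,1]\times\RR$ is invariant. If $\varphi$ is the standard Gaussian density, then
\[
\partial_y\big(z\,a(y)\varphi(z)\big)+\partial_z\big(a'(y)\varphi(z)\big)=za'(y)\varphi(z)-za'(y)\varphi(z)=0 .
\]
By Liouville's theorem the flow preserves $\varphi(z)\,dy\,dz$. If $(y(t),z(t))$ is a solution, then so is $(y(-t),-z(-t))$. This proves the claim about signs.

Let $M=1+|z(0)|$. For $|t|\le1$ we have $|z(t)|\le M$, and hence
\[
|\dot y|\le\frac M\kappa,\qquad
|\ddot z|=\kappa|\sin(\kappa y)|\,|\dot y|\le M,\qquad
|\ddot y|=|\dot z\,a(y)+z\,a'(y)\dot y|\le\frac{1+M^2}\kappa\le\frac{2M^2}\kappa .
\]
The three estimates now follow from Taylor's theorem.
\end{proof}

\section{Proofs for Section~\ref{sec:examples}}\label{app:examples}

\begin{proof}[Proof of Lemma~\ref{lem:l2}]
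Put $g=\hat f-f_0$, so that $|g(x)-g(y)|\le2\|x-y\|^\alpha$. Projection onto a convex set is a contraction, so $\|g\|_n\le\sigma\|\xi\|_n$. Also $\|g\|_\infty\le\|g\|_n+2d^{\alpha/2}$. Thus $\EE[\|g\|_\infty^2\mid X]\lesssim1$, and we may assume that $n$ is large.

Partition the cube into $k^d$ equal cells, where $k=\lfloor(n/(C_2\log n))^{1/d}\rfloor$. If $C_2$ is a large enough absolute constant, the Chernoff and union bounds show that, with probability at least $1-n^{-2}$, every cell contains between $nk^{-d}/2$ and $2nk^{-d}$ design points. On this event, comparing the values of $g$ within each cell gives
\[
\|g\|_{L_2}^2\lesssim\|g\|_n^2+k^{-2\alpha},\qquad\|g\|_n^2\lesssim\|g\|_{L_2}^2+k^{-2\alpha}.
\]
The complementary event depends only on the design, so it contributes $O(n^{-2})$ to either risk. The two risks therefore agree up to constant factors and an additive term of order $(n^{-1}\log n)^{2\alpha/d}$. This term is $o(n^{-2\alpha/(2\alpha+d)})$, and so is negligible compared with the rates in both theorems.
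\end{proof}

\end{document}
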